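\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\midp}{mid}
\allowdisplaybreaks

\title{Tight Bounds for Online Geometric Discrepancy\\ with a Known Horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose $n$ independent uniform points of $[0,1]$ are shown one at a time, and each must receive a sign before the next is seen. How well can all intervals be balanced once the last point is colored? Jiang, Kulkarni and Singla achieved discrepancy $n^{O(1/\log\log n)}$. Later work gives $O(\log^{3/2}n)$, which is optimal if balance is required at every moment.

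We show that when $n$ is known, the optimal discrepancy of the final coloring is $\Theta(\log n)$. We also settle two generalizations proposed by those authors. For stripes in $[0,1]^q$ the answer is $\Theta(\sqrt q\log(2n/q))$ for all $q\le n$. For axis-parallel boxes in any fixed dimension $d$, the online Tusn\'ady problem, it is $\Theta(\log^d n)$. For $d\ge2$ this lies strictly between the offline optimum $\log^{d-1/2}n$ and the all-times optimum $\log^{d+1/2}n$.
\end{abstract}

\section{Introduction}

Let $x_1,\dots,x_n$ be points with colors $\chi(t)\in\{-1,+1\}$, and let $\mathcal S$ be a family of sets. The \emph{imbalance} of $B\in\mathcal S$ is $\chi(B)=\sum_{t:\,x_t\in B}\chi(t)$, and the \emph{discrepancy} of the coloring is
\[
\sup_{B\in\mathcal S}|\chi(B)|.
\]
Geometric families admit colorings far better than random ones. Intervals on a line have discrepancy $1$, and axis-parallel boxes in dimension $d\ge 2$ have discrepancy $O(\log^{d-1/2}n)$~\cite{Nik17}. The latter bound was recently shown to be tight~\cite{Wei26,Lei26,Wen26}, even for uniform random points~\cite{Wei26,Lei26}.

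Jiang, Kulkarni and Singla~\cite{JKS19} asked what can be achieved when random points must be colored \emph{online}, and proved the bound $n^{O(1/\log\log n)}$ for intervals. Their paper mentions two objectives: the discrepancy of the final coloring, and the largest discrepancy seen at any time. We call the second one \emph{prefix discrepancy}. Their bound holds for both. So do its improvements, to $O(\log^3n)$ by Bansal, Jiang, Singla and Sinha~\cite{BJSS20} and to $O(\log^2n)$ by Alweiss, Liu and Sawhney~\cite{ALS21}. The optimal vector balancing algorithms of Kulkarni, Reis and Rothvoss~\cite{KRR24} and Aden-Ali~\cite{Ade26} give $O(\log^{3/2}n)$ for intervals and $O(\log^{d+1/2}n)$ for boxes.

No method that controls every prefix can do better. Indeed, arrival time acts as one more coordinate, so the lower bounds of Wei~\cite{Wei26} and Lei~\cite{Lei26} force prefix discrepancy $\Omega(\log^{d+1/2}n)$. This leaves the other objective.
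\begin{quote}
\emph{What is the smallest discrepancy that an online algorithm can achieve for the final coloring of $n$ random points?}
\end{quote}

\subsection{Our Results}

In all our problems the points are independent and uniform in a cube, the algorithm knows $n$, and it must fix $\chi(t)$ before seeing $x_{t+1}$. The upper bounds extend to any known product distribution by a quantile transform in each coordinate. ``W.h.p.'' means with probability $1-n^{-\alpha}$ for any fixed $\alpha$, on which constants may depend. ``Efficient'' means polynomially many operations on real numbers.

\medskip\noindent\textbf{Online Interval Discrepancy:} \emph{The points lie in $[0,1]$ and $\mathcal S$ is the family of intervals.}

\begin{theorem}\label{thm:int}
An efficient online algorithm achieves interval discrepancy $O(\log n)$ w.h.p. Every online algorithm has expected interval discrepancy $\Omega(\log n)$.
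\end{theorem}

The next problem is treated in~\cite{JKS19} for $q=2$ and posed there for general $q$.

\medskip\noindent\textbf{Online Stripe Discrepancy:} \emph{The points lie in $[0,1]^q$ and $\mathcal S$ consists of the sets $\{x:a\le x_i\le b\}$.}

\begin{theorem}\label{thm:stripe}
For $1\le q\le n$, the optimal expected stripe discrepancy of an online algorithm is $\Theta(\sqrt q\log(2n/q))$, with absolute constants. Moreover, an efficient online algorithm has discrepancy $O\big(\sqrt q\,(\log(2n/q)+s)\big)$ with probability at least $1-e^{-s}$, for every $s\ge0$.
\end{theorem}

The best earlier upper bound was $O(\sqrt q\log^{3/2}n)$, again from~\cite{KRR24,Ade26}. We know of no earlier lower bound for the final coloring above $\sqrt{q\log(2n/q)}$ (see~\cite{BJSS20}), even for $q=1$.

\medskip\noindent\textbf{Online Box Discrepancy:} \emph{The points lie in $[0,1]^d$, with $d$ fixed, and $\mathcal S$ is the family of axis-parallel boxes.}

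\begin{theorem}\label{thm:box}
For every fixed $d$, an efficient online algorithm achieves box discrepancy $O(\log^dn)$ w.h.p. Every online algorithm has expected box discrepancy $\Omega(\log^dn)$.
\end{theorem}

This improves both of the previous bounds, $\Omega(\log^{d-1/2}n)$ and $O(\log^{d+1/2}n)$. Finally, an adaptation of Wei's argument gives the dependence of prefix discrepancy on $q$.

\begin{theorem}\label{thm:prefix}
For $q\le n^{0.99}$, the optimal expected prefix discrepancy of stripes is $\Theta(\sqrt q\log^{3/2}n)$.
\end{theorem}

\subsection{Our Approach via Noise Absorption}

\noindent\textbf{The algorithms.} We let the imbalance grow as large as $\sqrt n$ along the way. Time is cut into phases, each about half as long as the one before. Within a phase, colors are independent coin flips whose bias depends on the location. The bias is chosen to cancel the random noise of the previous phase, and only the fine-scale part of that noise survives.

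The difficulty is that a bias must lie in $[-1,1]$ everywhere. Enforcing this by a union bound costs extra logarithms. For stripes we use Lipschitz envelopes and combine the coordinates with the complex Riesz product of Salem and Zygmund~\cite{SZ47}. For boxes, a location that runs out of capacity passes its load to a coarser scale. This resembles the truncate-and-project iteration of Lyubarskii and Vershynin~\cite{LV10}, run as a martingale.

\smallskip\noindent\textbf{The lower bounds.} We build a probability density on the test sets, multiplying it by one factor $1+\phi$ for each block of arrivals. Such products are classical in discrepancy theory~\cite{Hal81,Tem95}. Our factors come from $L^1$--$L^\infty$ duality, which lets us impose linear constraints on $\phi$. The constraints keep the density well spread and prevent later arrivals from undoing the gain.

\subsection{Further Related Work and Open Problems}

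Haar functions were used for online problems in~\cite{DFGR19,BJSS20}. Bansal and Spencer~\cite{BS20} obtained sharp final-time bounds for random sign vectors. In \emph{thinning} problems the algorithm may discard points. There, Bilyk and Steinerberger~\cite{BS25} obtain discrepancy $O(\log n)$ on the line. For two-sample thinning on the line, Lei~\cite{Lei26} separates the final and prefix objectives by letting late arrivals cancel bin totals. This is the closest precedent we know for our algorithms, although we may not discard anything. Lei also uses spectral estimates and counts of ternary vectors for lower bounds, as we do in Section~\ref{sec:distance}. We do not pursue the application to envy in~\cite{JKS19}; see~\cite{HPVX25} for direct methods.

Our upper bounds use the product structure of the distribution. Whether they hold for arbitrary distributions remains open.

\subsection{Roadmap}

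Section~\ref{sec:noise} sets up the phases and the notation. Sections~\ref{sec:stripe} and~\ref{sec:box} prove the upper bounds in Theorems~\ref{thm:stripe} and~\ref{thm:box}. Section~\ref{sec:lower} proves the lower bounds and Theorem~\ref{thm:prefix}. Theorem~\ref{thm:int} is the case $q=1$ of Theorem~\ref{thm:stripe}. The letters $c,C$ denote positive constants that may depend on $d$ but never on $n$ or $q$.

\section{Noise Absorption}\label{sec:noise}

\subsection{From Online Coloring to Noise Absorption}

When $r$ points remain, the next phase takes $\lceil r/2\rceil$ of them. This gives $J=O(\log n)$ phases, with lengths $m_j=\Theta(n2^{-j})$ satisfying $m_{j+1}\ge m_j/3$ and $m_J=1$.

Before phase $j$ we fix a function $g_j$ from the cube to $[-1,1]$, starting with $g_1=0$. During the phase, a point at $x$ gets color $+1$ with probability $(1+g_j(x))/2$. Define the signed measures
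\[
\xi_t=\chi(t)\delta_{x_t}-g_j\,dx,\qquad Z_j=\sum_{t\text{ in phase }j}\xi_t .
\]
Given the earlier phases, the $\xi_t$ are i.i.d.\ and centered, and $\E\,\xi_t(\theta)^2\le\|\theta\|_2^2$, where $\xi_t(\theta)=\int\theta\,d\xi_t$.

\medskip\noindent\textbf{Noise Absorption:} \emph{Given the noise $Z$ of a phase of length $m$, find a function $G$ with $|G|\le m/3$ such that the residual $\Err=Z-G\,dx$ is small on the sets of $\mathcal S$.}

\medskip
Having found $G$ for phase $j$, we put $g_{j+1}=-G/m_{j+1}$. The final imbalance of any set $B$ is then
\begin{equation}\label{eq:tele}
\chi(B)=\sum_{j<J}\Err_j(B)+Z_J(B),\qquad |Z_J(B)|\le2 .
\end{equation}
When discussing one phase, we condition on the earlier ones and drop the index $j$.

\subsection{Haar Functions}

Let $\mathsf A_r$ average a function on $[0,1)$ over the dyadic intervals of length $2^{-r}$. Put $\Delta_0=\mathsf A_0$ and $\Delta_r=\mathsf A_r-\mathsf A_{r-1}$. For a \emph{shape} $r\in\mathbb Z_{\ge0}^d$ of \emph{level} $|r|=\sum_i r_i$, let $\Delta_r=\bigotimes_i\Delta_{r_i}$.

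The range of $\Delta_r$ has an orthonormal basis of Haar functions. Their supports $R$ are congruent dyadic boxes that tile the cube, with $2^{-|r|}\le|R|\le2^{d-|r|}$. Each function equals $\pm|R|^{-1/2}$ on its support. Write $R_r(z)$ for the support containing $z$.

The projection $P_\ell=\sum_{|r|\le\ell}\Delta_r$ has rank $D_\ell=\Theta(2^\ell(\ell+1)^{d-1})$ for $\ell\ge0$, and is zero for $\ell<0$. It acts on measures through its kernel. For the Haar functions of any finite set of shapes, $\sum_hh(x)^2$ equals their number $D$ at every $x$. Hence $\|\theta\|_\infty\le\sqrt D\,\|\theta\|_2$ on their span.

The following standard overlap estimate is proved in Appendix~\ref{app}.

\begin{fact}\label{fact:overlap}
Let $\ell\ge0$ and $N_\ell(x,z)=\#\{r:|r|>\ell,\ x\in R_r(z)\}$. For every $z$,
\[
\int N_\ell(x,z)^8\,dx\le C2^{-\ell}(\ell+1)^{d-1}.
\]
If $x_i\ne z_i$ for all $i$, then $|((1-P_\ell)\one_{[0,z]})(x)|$ and $|((1-P_\ell)\one_{[x,1]})(z)|$ are at most $N_\ell(x,z)$. Also $\|P_\ell\one_{[0,z]}\|_\infty\le(\ell+1)^{d-1}$.
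\end{fact}

Since $N_\ell$ is integer valued, the displayed bound also controls its second moment and the measure of its support.

\section{Online Interval and Stripe Discrepancy}\label{sec:stripe}

\subsection{Our Algorithm}

Fix a phase of length $m$, and let $W_i(z)=Z(\{x:x_i\le z\})$. For a \emph{capacity} $a\ge0$ define
\[
e_{i,a}(z)=\sup_{y\in[0,1]}\big(|W_i(z)-W_i(y)|-am|z-y|\big)\ \ge0 .
\]

\begin{lemma}\label{lem:riesz}
If $\sum_ia_i^2\le24^{-2}$, there is a function $G$ with $|G|\le m/3$ such that, for all $i$ and $z$,
\[
|\Err(\{x:x_i\le z\})|\le e_{i,a_i}(z)+2e_{i,a_i}(0)+e_{i,a_i}(1).
\]
\end{lemma}

\begin{proof}
The envelope $\widetilde W_i(z)=\inf_y(W_i(y)+a_im|z-y|)$ is $a_im$-Lipschitz, and $0\le W_i-\widetilde W_i\le e_{i,a_i}$. Put $w_i=\widetilde W_i(1)-\widetilde W_i(0)$ and $G_i=\widetilde W_i'-w_i$. Then $\int G_i=0$ and $|G_i|\le2a_im$.

The total mass $w=W_i(1)$ does not depend on $i$. Let $\bar w$ be the point of $[-m/6,m/6]$ nearest to $w$. Since $|w_i|\le m/6$ and $W_i(0)=0$ almost surely,
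\[
|\bar w-w_i|\le|w-w_i|\le e_{i,a_i}(0)+e_{i,a_i}(1).
\]
Define
\[
G(x)=\bar w+\frac m{12}\,\mathrm{Im}\prod_{i=1}^q\Big(1+\sqrt{-1}\cdot\frac{12\,G_i(x_i)}m\Big).
\]
The product has modulus at most $\exp(\frac12\sum_i(24a_i)^2)<2$, so $|G|\le m/3$. Every factor has mean one, so the $i$th marginal of $G$ is $\bar w+G_i$. Therefore
\[
\Err(\{x:x_i\le z\})=W_i(z)-\widetilde W_i(z)+\widetilde W_i(0)-z(\bar w-w_i).\qedhere
\]
\end{proof}

It remains to choose the capacities. We choose them after seeing $Z$, which avoids a union bound over the coordinates.

Cut $[0,1]$ into dyadic cells of the largest length not exceeding $\min(1,q/m)$. Let $e^*_{i,a}(z)$ be the supremum of $e_{i,a}$ over the cell containing $z$. Let $A_i$ be the sum of the functions $e^*_{i,a_i}$ from all earlier phases. Set
\[
\kappa=\sqrt{q\min(m,q)},\qquad\tau_m=3072\sqrt\kappa,\qquad\tau=3072\sqrt q,\qquad a(p)=\frac{64p}{\tau_m}=\frac p{48\sqrt\kappa}.
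\]
Coordinate $i$ has the potential $\Phi_i=\int_0^1e^{A_i/\tau}dz$ and the probability measure $d\pi_i=\Phi_i^{-1}e^{A_i/\tau}dz$. For an integer $T\ge1$, let $p_i(T)$ be the least integer $p\ge0$ for which either $p>2\sqrt\kappa$ or
\begin{equation}\label{eq:target}
\int\exp\big(e^*_{i,a(p)}/\tau_m\big)\,d\pi_i\le e^T .
\end{equation}

The algorithm finds the least $T=T^*$ with $\sum_ip_i(T)^2\le4\kappa$, and applies Lemma~\ref{lem:riesz} with $a_i=a(p_i(T^*))$. These capacities satisfy $\sum_i a_i^2\le24^{-2}$, and \eqref{eq:target} holds for every $i$.

The algorithm is efficient. Each $W_i$ is piecewise linear, and taking the envelope at most triples the number of pieces, so this number stays polynomial over $O(\log n)$ phases.

\subsection{Proof of the Upper Bound in Theorem~\ref{thm:stripe}}

\begin{lemma}\label{lem:T}
In every phase, $\p[T^*>T]\le Ce^{-T}$ for all integers $T\ge1$.
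\end{lemma}

\begin{proof}[Proof of the upper bound from Lemma~\ref{lem:T}]
Put $\omega_j=\tau_{m_j}/\tau\le1$. These weights decay geometrically once $m_j<q$, so $\sum_j\omega_j=O(\log(2n/q))$.

By \eqref{eq:target} and Jensen's inequality, phase $j$ increases every $\log\Phi_i$ by at most $\omega_jT^*_j$. By Lemma~\ref{lem:T} and Jensen's inequality, the conditional expectation of $e^{\omega_jT_j^*/2}$ is at most $C^{\omega_j}$. So with probability at least $1-e^{-s}$, all the final potentials satisfy
\[
\log\Phi_i\le\sum_j\omega_jT_j^*\le C\log(2n/q)+2s.
\]
The final $A_i$ is constant on the cells of the first phase, of which there are at most $2n/q$. Hence $\max A_i\le\tau(\log\Phi_i+\log(2n/q))$. By \eqref{eq:tele} and Lemma~\ref{lem:riesz}, every stripe in direction $i$ has absolute imbalance at most $8\max A_i+4$. Integrating over $s$ gives the bound in expectation.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:T}]
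Write $\osc_I=\sup_I-\inf_I$. Let $I$ be an interval, let $0<\lambda\le1/4$, and let $\varepsilon_t$ be independent fair signs. Symmetrization and L\'evy's maximal inequality give
\begin{equation}\label{eq:osc}
\E e^{\lambda\osc_IW_i}\le2\,\E e^{4\lambda|\sum_t\varepsilon_t\one_I(x_{t,i})|}\le4\big(1+|I|(\cosh4\lambda-1)\big)^m\le4e^{16\lambda^2m|I|}.
\end{equation}
Let $0<a\le1$ and $h=1/(a^2m)$. If $|I_0|\le h$ and $I_k$ is the $kh$-neighborhood of $I_0$ in $[0,1]$, then $|I_k|\le3kh$ and
\[
\sup_{I_0}e_{i,a}\le\max_{k\ge1}\big(\osc_{I_k}W_i-(k-1)/a\big).
\]
Taking $\lambda=a/64$ in \eqref{eq:osc}, we get $\E\exp(\lambda\sup_{I_0}e_{i,a})\le\sum_k4e^{3k/256-(k-1)/64}\le C$.

A cell is covered by at most $1+a^2\min(m,q)$ such intervals $I_0$. For $a=a(p)$ with $1\le p\le2\sqrt\kappa$, this yields $\E\exp(p\,e^*_{i,a}(z)/\tau_m)\le Cp^2$ for every $z$. By the inequalities of Jensen and Markov,
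\[
\p[p_i(T)>p]\le Cp^2e^{-pT}\qquad(p\ge1),
\]
the left side being zero for $p>2\sqrt\kappa$. Writing $p_i=p_i(T)$, we conclude that $\E[p_i^2\one_{p_i\ge2}]\le Ce^{-T}$ and $\E p_i^4\le C$.

\smallskip\noindent\textbf{Case 1: $m\ge q$.} Here $\kappa=q$. If $\sum_i p_i^2>4q$ then $\sum_i p_i^2\one_{p_i\ge2}>3q$, which has probability at most $Ce^{-T}$.

\smallskip\noindent\textbf{Case 2: $m<q$.} Put $u=(q/m)^{1/4}$, so that $\tau_m=3072u\sqrt m$ and $q/\kappa=u^2$. If $p_i>0$ then $\osc_{[0,1]}W_i>T\tau_m$. By \eqref{eq:osc} with $\lambda=1/(4\sqrt m)$, this has probability at most $Ce^{-4Tu}$. Cauchy--Schwarz gives $\E p_i^2\le Ce^{-2Tu}$. Hence $\p[\sum_i p_i^2>4\kappa]\le Cu^2e^{-2Tu}\le Ce^{-T}$.
\end{proof}

\section{Online Box Discrepancy}\label{sec:box}

The case $d=1$ is covered by Section~\ref{sec:stripe}, so let $d\ge2$. Put $L=\log_2n$ and $\sigma=L^{d-1}\ge L$.

\subsection{Our Algorithm}

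Fix $C_1\ge1$ such that $D_\ell\le C_12^\ell\sigma$ for $0\le\ell\le L$. For a phase of length $m$, let $\ell$ be the largest integer, possibly negative, with $C_12^\ell\sigma\le m/24$. \emph{Layer} $k\ge0$ has a projection and a capacity,
\[
Q_k=P_{\ell-6k},\qquad\kappa_k=2^{-k}m/12 .
\]
The rank $n_k$ of $Q_k$ is at most $64^{-k}m/24$.

We feed in the measures $\xi_1,\dots,\xi_m$ of the phase one at a time. Layer $k$ stores a function $G^k_t$, initially zero, and is \emph{saturated} on the set $\Omega^k_t=\{|G^k_t|\ge\kappa_k\}$. At step $t$, put $\eta^0_t=\xi_t$, and for $k=0,1,\dots$ put
\[
\gamma^k_t=Q_k\eta^k_t,\qquad G^k_t=G^k_{t-1}+(1-\one_{\Omega^k_{t-1}})\gamma^k_t,\qquad\eta^{k+1}_t=\one_{\Omega^k_{t-1}}\gamma^k_t .
\]
The sets $\Omega^k_t$ increase with $t$. We output $G=\sum_kG^k_m$. There are $O(L)$ nonzero layers, and all the stored functions are constant on a grid of at most $n^d$ cells. So the algorithm is efficient.

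Projections and multiplications by indicators are contractions of $L^2$. Therefore
\begin{equation}\label{eq:jump}
\|\gamma^k_t\|_2\le\|Q_0\xi_t\|_2\le2\sqrt{n_0},\qquad\|\gamma^k_t\|_\infty\le2\sqrt{n_0n_k}\le4^{-k}\kappa_k .
\end{equation}
It follows that $|G^k_t|\le2\kappa_k$, and so $|G|\le m/3$ as required. Taking adjoints gives, for any $u\in L^2$,
\begin{equation}\label{eq:adj}
\langle\gamma^k_t,u\rangle=\xi_t(\theta),\qquad\theta=Q_0\one_{\Omega^0_{t-1}}Q_1\cdots\one_{\Omega^{k-1}_{t-1}}Q_ku,\qquad\|\theta\|_2\le\|u\|_2 .
\end{equation}
If $u$ is \emph{predictable}, that is, determined before step $t$, then so is $\theta$. The value $\gamma^k_t(y)$ is the case $u=Q_k\delta_y$, for which $\|u\|_2^2=n_k$.

\subsection{Proof of the Upper Bound in Theorem~\ref{thm:box} using a Saturation Lemma}

\begin{lemma}[Saturation Lemma]\label{lem:sat}
For every $\alpha$ there is $\Lambda=\Lambda(\alpha,d)$ such that, for any layer $k$ and any fixed measurable set $A$, each of the following holds with probability at least $1-n^{-\alpha}$.
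\begin{enumerate}
\item[(i)] $|A\cap\Omega^k_m|\le\Lambda\,(16^{-4k}|A|+4^kL/m)$.
\item[(ii)] If $16^k\ge\Lambda L$, then $\Omega^k_m=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of the upper bound from Lemma~\ref{lem:sat}]
W.h.p.\ every axis-parallel slab of width $1/n$ contains $O(L)$ points. By inclusion--exclusion, it therefore suffices to treat the $n^d$ boxes $B=[0,z]$ with $z\in\{1/n,\dots,1\}^d$. Fix one of them, and take $\alpha$ large enough for union bounds over all boxes, phases and layers.

In a given phase let $f_k=(1-Q_k)\one_B$. The recursion gives $\xi_t-\sum_k(G^k_t-G^k_{t-1})=\sum_k(1-Q_k)\eta^k_t$. By \eqref{eq:adj},
\begin{equation}\label{eq:mart}
\Err(B)=\sum_{t=1}^m\xi_t(f_0+\theta_t),\qquad\|\theta_t\|_2\le\sum_{k\ge0}\|\one_{\Omega^k_m}f_{k+1}\|_2,
\end{equation}
where $\theta_t$ is predictable and lies in the range of $Q_0$.

Let $A_k=\{f_k\neq0\}$. We have $m2^{-\ell}\le C\sigma$, so Fact~\ref{fact:overlap} shows that
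\[
m|A_k|,\quad m\|f_k\|_2^2,\quad m\|f_k\|_8^8\ \le\ C\,64^k\sigma^2,\qquad\text{and}\qquad\|f_0\|_\infty\le C\sigma.
\]
These bounds also hold, trivially, when $\ell-6k<0$.

Let $k^*$ be the least $k$ with $16^k\ge\Lambda L$. By (ii), w.h.p.\ layer $k^*$ is never saturated, and then neither is any later layer. For $k<k^*$, H\"older's inequality and (i) with $A=A_{k+1}$ give, w.h.p.,
\[
m\|\one_{\Omega^k_m}f_{k+1}\|_2^2\le C(64^k\sigma^2)^{1/4}\big(2^{-10k}\sigma^2+4^kL\big)^{3/4}\le C\sigma^2\big(64^{-k}+(16^k/L)^{3/4}\big).
\]
The last step uses $\sigma\ge L$. Taking square roots and summing over $k<k^*$ shows that w.h.p.\ $\|\theta_t\|_2\le C\sigma/\sqrt m$ for all $t$.

Replace $\theta_t$ by zero whenever it violates this bound. The change is predictable, and w.h.p.\ it alters nothing. Now $\|f_0+\theta_t\|_2^2\le C\sigma^2/m$ and $\|\theta_t\|_\infty\le\sqrt{n_0}\|\theta_t\|_2\le C\sigma$. So the sum of \eqref{eq:mart} over all phases is a martingale with increments $O(\sigma)$ and total conditional variance $O(\sigma^2L)$. By Freedman's inequality~\cite{Fre75}, it is $O(\sigma L)=O(\log^dn)$ w.h.p. Equation \eqref{eq:tele} finishes the proof.
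\end{proof}

\subsection{Proof of the Saturation Lemma}

We first show that the noise is subgaussian in the range we need. Write $\E_{t-1}$ for expectation given everything before step $t$.

\begin{lemma}\label{lem:subg}
If $\theta$ is predictable, lies in the range of $Q_0$, and has $\|\theta\|_2^2\le L/m$, then $\E_{t-1}e^{\xi_t(\theta)}\le e^{CL/m}$.
\end{lemma}

\begin{proof}
Write $\theta=\sum_{s\ge0}\theta_s$, where $\theta_s$ collects the shapes with $r_1=s$. These shapes have at most $C2^\ell L^{d-2}\le Cm/L$ Haar functions. Hence $b_s=\|\theta_s\|_\infty$ satisfies $\sum_sb_s^2\le C(m/L)\|\theta\|_2^2\le C$.

For $s\ge1$, flipping the $s$th binary digit of the first coordinate negates $\theta_s$ and fixes $\theta_{<s}$. Thus $\int\cosh\theta_{\le s}=\int\cosh\theta_{<s}\cosh\theta_s$, and this also holds for $s=0$. So $u_s=\int\cosh\theta_{\le s}-1$ satisfies
\[
u_s\le e^{b_s^2}\big(u_{s-1}+\|\theta_s\|_2^2\big),\qquad u_{-1}=0.
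\]
This gives $\int\cosh\theta-1\le C\|\theta\|_2^2$. Finally, with $X=\chi(t)\theta(x_t)$,
\[
\log\E_{t-1} e^{X-\E_{t-1} X}\le\E_{t-1}(e^X-1-X)\le2\,\E_{t-1}(\cosh X-1)\le CL/m.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sat}]
Put $v=16^{-k}$, $\rho=4^k/m$, $U_t=G^k_t/\kappa_k$ and $\zeta_t=U_t-U_{t-1}$. By \eqref{eq:jump} and \eqref{eq:adj},
\[
|U_t|\le2,\qquad\zeta_t^2\le v,\qquad\E_{t-1}\zeta_t(y)^2\le Cv/m,\qquad\|\zeta_t\|_2^2\le C\rho .
\]

(ii) For fixed $y$, we have $\zeta_t(y)=\xi_t(\theta)$ for a predictable $\theta$ with $\|\theta\|_2^2\le Cv/m$. Applying Lemma~\ref{lem:subg} to $\pm c\sqrt{L/v}\,\theta$ at each step gives
\[
\p[|U_m(y)|\ge1]\le2\exp\big(CL-c\sqrt{L/v}\big)\le2\exp\big(CL-c\sqrt\Lambda L\big).
\]
A union bound over the grid cells proves (ii) for large $\Lambda$.

(i) Let $Y_t=\int_AU_t^8$, so that $|A\cap\Omega^k_m|\le Y_m$. By Taylor's theorem, $Y_t-Y_{t-1}\le X_t+V_t$, where
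\[
X_t=8\int_AU_{t-1}^7\zeta_t,\qquad V_t=C\int_A(U_{t-1}^6+\zeta_t^6)\,\zeta_t^2 .
\]
Let $Y^*=\Lambda(v^4|A|+\rho L)$, and stop the process when $Y_t$ first reaches $Y^*$. If this happens, one of the stopped sums $\sum X_t$ and $\sum V_t$ is at least $Y^*/2$.

We have $0\le V_t\le C\rho$. Up to the stopping time, H\"older's inequality gives
\[
\E_{t-1}V_t\le\frac{Cv}m\big(Y_{t-1}^{3/4}|A|^{1/4}+v^3|A|\big)\le\frac{C\Lambda^{-1/4}Y^*}m .
\]
For large $\Lambda$, the Chernoff bound for adapted sequences yields $\p[\sum V_t\ge Y^*/2]\le e^{-cY^*/\rho}\le e^{-c\Lambda L}$.

By \eqref{eq:adj}, $X_t=\xi_t(\theta)$ for a predictable $\theta$ with $\|\theta\|_2^2\le CY_{t-1}/\kappa_k^2\le C\rho Y^*/m$. Applying Lemma~\ref{lem:subg} to $c\sqrt{L/(\rho Y^*)}\,\theta$ gives
\[
\p\Big[\sum X_t\ge Y^*/2\Big]\le\exp\big(CL-c\sqrt{LY^*/\rho}\big)\le\exp\big(CL-c\sqrt\Lambda L\big).
\]
For large $\Lambda$, the two probabilities sum to at most $n^{-\alpha}$.
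\end{proof}

\section{Lower Bounds}\label{sec:lower}

We treat stripes and boxes together. A point is now a uniform tuple $x=(x^1,\dots,x^q)$ with $x^i\in[0,1]^d$. The \emph{test space} is $[q]\times[0,1]^d$ with its uniform probability measure. Define
\[
w_x(i,z)=\one[x^i\le z],\qquad F=\sum_{t\le n}\chi(t)\,w_{x_t}.
\]
Then $\|F\|_\infty$ is at most the stripe discrepancy when $d=1$, and at most the box discrepancy when $q=1$.

\begin{theorem}\label{thm:lower}
If $n/q$ exceeds a constant depending on $d$, every online algorithm has $\E\|F\|_\infty\ge c\sqrt q\log^d(n/q)$.
\end{theorem}

This implies the lower bounds in Theorems~\ref{thm:int}--\ref{thm:box}, apart from two easy cases. For bounded $n$, the discrepancy is at least $1$. For large $n$ with $q\le n\le Cq$, fix a coloring and consider the $q$ independent sums $\sum_t\chi(t)\,\mathrm{sign}(x_{t,i}-\frac12)$. Each is a difference of two stripe imbalances. The probability that all are at most $\varepsilon\sqrt n$ in absolute value is at most $(C'(\varepsilon+n^{-1/2}))^q\le4^{-n}$ for small $\varepsilon$. A union bound over the colorings gives discrepancy $\Omega(\sqrt q)$.

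\subsection{Proof of Theorem~\ref{thm:lower} using a Distance Lemma}

The projection $P_\ell$ acts separately on each of the $q$ cubes of the test space. Its range $V_\ell$ has dimension $qD_\ell$. An orthonormal basis is given by the Haar functions of the individual cubes, multiplied by $\sqrt q$. The space $V_\ell$ contains the indicator of every dyadic box of volume at least $2^{-\ell}$. Here and below, volume is measured within one cube.

\begin{defn}
A bounded function $M\ge0$ on the test space is \emph{$\ell$-flat} if its average over every dyadic box of volume $2^{-u}$ equals $1$ when $u\le\ell$, and is at most $2\cdot2^{(u-\ell)/4}$ when $u>\ell$.
\end{defn}

Such an $M$ is a probability density, and it is also $\ell'$-flat for $\ell'\le\ell$. Put $\sigma_\ell=\sqrt q\,\ell^{d-1}$.

\begin{lemma}[Distance Lemma]\label{lem:dist}
There are positive integers $K,b_0$ and a constant $c_0>0$, depending only on $d$, with the following property. Let $\ell\ge b_0$, $D=qD_\ell$ and $m=KD$. Fix an $(\ell+b_0)$-flat density $M$, a function $F_0\in L^1(M)$, and a subspace $H\subseteq L^1(M)$ of dimension at most $2D$. With probability at least $0.9$, independent uniform points $x_1,\dots,x_m$ satisfy
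\[
\dist_{L^1(M)}\Big(F_0+\sum_{t=1}^m\chi(t)w_{x_t},\ H\Big)\ge c_0\sigma_\ell\qquad\text{for all }\chi\in\{-1,+1\}^m .
\]
\end{lemma}

We use one fact from linear algebra several times. It follows by discarding the top $D$ singular vectors.
\begin{equation}\label{eq:hs}
\text{If }\|T\|_{\HS}^2\le\lambda^2D,\text{ then }T\text{ has norm at most }\lambda\text{ on a subspace of codimension at most }D.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lower} from Lemma~\ref{lem:dist}]
Let $b\ge\max(b_0,4)$ be a large integer constant. Counting backward from the last arrival, form consecutive blocks $1,\dots,J$, where block $j$ has $KqD_{jb}$ points and $J$ is as large as possible. Then $J=\Theta(\log(n/q))$. Let $F_j$ be the partial sum of $F$ at the end of block $j$.

Start from $M_{J+1}=1$. At the end of block $j$ we define $M_j=M_{j+1}(1+\phi_j)$, where $|\phi_j|\le1$ and $\phi_jM_{j+1}$ is orthogonal to $V_{jb}$. Any such choice makes $M_j$ a $jb$-flat density. Indeed, $M_j-1$ is orthogonal to $V_{jb}$, which handles $u\le jb$. For $u>jb$, let $k=\lceil(u-jb)/b\rceil$, and put $M_i=1$ for $i>J$. Then $M_j\le2^kM_{j+k}$, and $M_{j+k}$ has average $1$ on dyadic boxes of volume $2^{-u}$.

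We now choose $\phi_j$. Write $\ell=jb$, $D=qD_\ell$ and $M=M_{j+1}$. Define $T:L^2(M)\to L^2(dx)$ by
\[
(T\phi)(x)=\int\big((1-P_\ell)w_x\big)\,\phi\,M .
\]
By Fact~\ref{fact:overlap}, $\|T\|_{\HS}^2\le C2^{-\ell}\ell^{d-1}\le C\sigma_\ell^2/D$. Let $H$ be spanned by $V_\ell$ and the top $D$ right singular vectors of $T$. As in \eqref{eq:hs}, $T$ has norm at most $C\sigma_\ell/D$ on the orthogonal complement of $H$ in $L^2(M)$.

By the Hahn--Banach theorem, this complement contains a function $\phi_j$ with $|\phi_j|\le1$ and
\[
\int F_j\phi_jM=\dist_{L^1(M)}(F_j,H).
\]
We take the one of least $L^2(M)$ norm. Both $M$ and $H$ are determined before block $j$ begins. So Lemma~\ref{lem:dist} gives $\E\int F_j\phi_jM\ge0.9c_0\sigma_\ell$.

Since $\phi_jM$ is orthogonal to $V_\ell$, a later arrival $x$ changes this integral by $\pm\int w_x\phi_jM=\pm(T\phi_j)(x)$. The algorithm is online, so $x$ is independent of $T\phi_j$. The expected absolute change is therefore at most $C\sigma_\ell/D$, whichever color $x$ receives. There are at most $CK2^{-b}D$ later arrivals. For large $b$ we obtain
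\[
\E\int F\phi_jM_{j+1}\ge(0.9c_0-CK2^{-b})\sigma_{jb}\ge c_0\sigma_{jb}/2 .
\]
Finally, $\sum_j\phi_jM_{j+1}=M_1-1$ has $L^1$ norm at most $2$. Hence
\[
2\,\E\|F\|_\infty\ge\frac{c_0}2\sum_{j=1}^J\sqrt q\,(jb)^{d-1}\ge c\sqrt q\log^d(n/q).\qedhere
\]
\end{proof}

\subsection{Proof of the Distance Lemma}\label{sec:distance}

We draw $2m$ points, show that few partial colorings of them come close to $H$, and then keep a random half of the points. Write $\sigma=\sigma_\ell$. The constants are chosen in the order $K,b_1,b_2,b_0$, with $d\le b_1\le b_2\le b_0$. The first of them is an absolute constant, fixed in Step~4. Put $\ell_1=\ell+b_1$ and $\ell_2=\ell+b_2$. Both are at most $2\ell$.

Draw independent uniform points $x_1,\dots,x_{2m}$, and let $Wy=\sum_ty_tw_{x_t}$ for $y\in\R^{2m}$. Independently, draw test points $z_1,\dots,z_k$ from the density $M$. Here $k/D$ is a large constant chosen after $b_2$. Write $\|f\|_*^2=\frac1k\sum_{i=1}^kf(z_i)^2$.

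\medskip\noindent\textbf{Step 1: the points are nearly orthogonal at level $\ell_1$.}
Consider the $S=\Theta(\ell^{d-1})$ shapes of level $\ell_1$ with no zero entry. Let $h$ be a Haar function of such a shape, supported on $R=\prod_jR_j$ in the $i$th cube. Then $|R|=2^{d-\ell_1}$ and
\[
\langle w_x,h\rangle=\pm(|R|/q)^{1/2}\lambda_R(x^i),\qquad\lambda_R(u)=\prod_{j=1}^d\frac{\dist(u_j,\R\setminus R_j)}{|R_j|}\le\one_R(u),
\]
with a sign that does not depend on $x$. Define $\Gamma_{st}=\sum_{i,R}\lambda_R(x_s^i)\lambda_R(x_t^i)$. By Bessel's inequality,
\[
\|P_{\ell_2}Wy\|_2^2\ge q^{-1}2^{-\ell_1}\,y^\top\Gamma y.
\]

A diagonal entry of $\Gamma$ is a sum of $qS$ identically distributed, almost surely positive terms, whose law depends only on $d$. By Markov's inequality, applied twice, there is $\delta=\delta(K,d)>0$ such that with probability $0.99$ at most $D$ indices have $\Gamma_{tt}<4\delta qS$.

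The off-diagonal entries have a common mean $\mu\le qS2^{d-\ell_1}$, which is at most $\delta qS$ for large $b_1$. By Fact~\ref{fact:overlap} and independence across the $q$ cubes, their variance is at most $CqS2^{-\ell_1}$. So the centered off-diagonal part $\Gamma'$ satisfies
\[
\E\|\Gamma'\|_{\HS}^2\le Cm^2qS2^{-\ell_1}\le CK^22^{-b_1}(qS)^2D .
\]
For large $b_1$, we thus have $\|\Gamma'\|_{\HS}^2\le(\delta qS)^2D$ with probability $0.99$.

Restrict to vectors $y$ that vanish at the indices with a small diagonal entry, have coordinate sum zero, and lie in the subspace given by \eqref{eq:hs} for $\Gamma'$. For these vectors, $y^\top\Gamma y\ge2\delta qS\|y\|_2^2$. So with probability $0.98$, on a subspace of codimension at most $3D$,
\begin{equation}\label{eq:step1}
\|P_{\ell_2}Wy\|_2\ge4\nu\|y\|_2,\qquad\nu=c_1\sigma/\sqrt m .
\end{equation}
Here $c_1>0$ depends only on $K$, $b_1$ and $d$.

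\medskip\noindent\textbf{Step 2: the higher levels are negligible.}
View $(1-P_{\ell_2})W$ as a map into $(\R^k,\|\cdot\|_*)$. By Fact~\ref{fact:overlap}, its expected squared Hilbert--Schmidt norm is at most $Cm2^{-\ell_2}\ell^{d-1}\le CK2^{-b_2}\sigma^2$. For large $b_2$, this is at most $\nu^2D/100$. So with probability $0.99$, on a subspace of codimension at most $D$,
\begin{equation}\label{eq:step2}
\|(1-P_{\ell_2})Wy\|_*\le\nu\|y\|_2 .
\end{equation}

\medskip\noindent\textbf{Step 3: the test points see most of $V_{\ell_2}$.}
Let $\Sigma$ be the Gram matrix of the Haar basis of $V_{\ell_2}$ in $L^2(M)$. Let $\widehat\Sigma$ be its Gram matrix for $\|\cdot\|_*$. Since $\sum_hh(z)^2=qD_{\ell_2}$, for large $k/D$ we have
\[
\E\|\widehat\Sigma-\Sigma\|_{\HS}^2\le(qD_{\ell_2})^2/k\le D/1000 .
\]

Next we compare $\Sigma$ with the identity. Let $h,h'$ have shapes $r,r'$. Let $s$ be the coordinatewise maximum of $r$ and $r'$, and put $u=|s|$. The product $hh'$ is constant on the cells of a partition into dyadic boxes of volume $2^{-u}$, and is nonzero on at most $2^d$ of them. If $u\le\ell+b_0$, flatness gives $\int hh'M=\int hh'$. Otherwise $h\ne h'$, and flatness gives
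\[
\Big|\int hh'M\Big|\le C\,2^{(|r|+|r'|)/2-u}\,2^{j/4},\qquad j=u-\ell_2>b_0-b_2.
\]
For given $r$ and $r'$, at most $q2^u$ pairs $h,h'$ have overlapping supports. For given $s$, the sum of $2^{|r|}$ over all $r\le s$ with $|r|\le\ell_2$ is at most $C2^{\ell_2}j^d$. There are at most $C(\ell j)^{d-1}$ shapes $s$ of level $\ell_2+j$. Therefore, for large $b_0$,
\[
\|\Sigma-I\|_{\HS}^2\le Cq2^{\ell_2}\ell^{d-1}\sum_{j>b_0-b_2}2^{-j/2}j^{3d}\le D/1000 .
\]

It follows that $\|\widehat\Sigma-I\|_{\HS}^2\le D/4$ with probability $0.99$. By \eqref{eq:hs}, we then have $\|f\|_*\ge\|f\|_2/2$ on a subspace of $V_{\ell_2}$ of codimension at most $D$. Combine this with \eqref{eq:step1} and \eqref{eq:step2}. With probability at least $0.96$,
\begin{equation}\label{eq:rank}
\|Wy\|_*\ge\nu\|y\|_2\quad\text{on a subspace of $\R^{2m}$ of codimension at most }5D .
\end{equation}

\medskip\noindent\textbf{Step 4: few partial colorings come close to $H$.}
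Assume \eqref{eq:rank}. Fix pointwise representatives of $F_0$ and of a basis of $H$. For a small constant $\varepsilon>0$, let
\[
\mathcal Y=\Big\{y\in\{0,\pm1\}^{2m}:\ \frac1k\sum_{i=1}^k|(F_0+Wy-f)(z_i)|\le\varepsilon\sigma\text{ for some }f\in H\Big\}.
\]
We claim that $|\mathcal Y|\le2^m$.

Choose a constant $\beta>0$ so small that $\beta k\le D$ and $[k]$ has at most $2^D$ subsets of size at most $\beta k$. For each $y\in\mathcal Y$ fix a witness $f$. Then $|F_0+Wy-f|$ exceeds $\varepsilon\sigma/\beta$ on a set $X$ of at most $\beta k$ test points. Classify the vectors $y$ according to $X$.

Fix a class. Let $\Pi$ be the orthogonal projection of $\R^k$ whose kernel is spanned by the restriction of $H$ and the coordinate vectors of $X$. This kernel has dimension at most $3D$. By \eqref{eq:rank}, at most $8D$ of the $2m$ singular values of $\Pi W$ are below $\nu$. Let $U$ be the span of the corresponding right singular vectors. For $y,y'$ in the class and small $\varepsilon$,
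\[
\dist(y-y',U)\le\frac{\|\Pi W(y-y')\|_*}\nu\le\frac{2\varepsilon\sqrt m}{\beta c_1}\le\sqrt D .
\]

Fix $y'$. The projection of $y-y'$ onto $U$ has norm at most $2\sqrt{2m}$. Taking a $\sqrt D$-net of that ball in $U$, we cover the class by at most $(1+4\sqrt{2K})^{8D}$ balls of radius $2\sqrt D$. Two ternary vectors in one such ball differ in at most $16D$ coordinates, so each ball contains at most $(CK)^{16D}$ of them. Altogether $|\mathcal Y|\le(CK)^{Cm/K}$ for an absolute constant $C$. Choosing $K$ large proves the claim.

\medskip\noindent\textbf{Step 5: a random half.}
Let $I$ be an independent uniform $m$-element subset of $[2m]$. The probability that $I$ is the support of some $y\in\mathcal Y$ is at most $0.04+2^m/\binom{2m}m\le0.05$.

The points $(x_t)_{t\in I}$ are independent and uniform. Suppose some coloring of them has distance less than $\varepsilon\sigma/2$ in the statement of the lemma. By Markov's inequality over the test points, that coloring lies in $\mathcal Y$ with conditional probability at least $1/2$. Hence such a coloring exists with probability at most $0.1$. This proves Lemma~\ref{lem:dist} with $c_0=\varepsilon/2$. \qed

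\subsection{Prefix Discrepancy}

\begin{proof}[Proof of Theorem~\ref{thm:prefix}]
By~\cite{KRR24}, any fixed sequence of vectors of Euclidean norm at most $1$ can be signed online so that every prefix sum is $O(1)$-subgaussian. Apply this to the incidence vectors of the dyadic stripes of width at least $1/n$, which have norm $O(\sqrt{q\log n})$. W.h.p.\ every stripe is a disjoint union of $O(\log n)$ such stripes, up to $O(\log n)$ points. A union bound gives $O(\sqrt q\log^{3/2}n)$.

The lower bound is Wei's oscillation argument~\cite{Wei26}, averaged over the coordinates. We may assume that $n$ is a large power of $3$. Write $n=A3^h$, with the integer $A\ge1$ chosen below.

For a coordinate $i$ and an interval $I$, let $a_I(t)$ be the imbalance of $\{x:x_i\le z\}$ at time $t$, averaged over the two endpoints $z$ of $I$. For $0\le j\le h$, let $O_j$ be the average of $\osc_Ba_I$ over all $i$, all triadic $I$ of length $3^{-j}$, and all triadic blocks $B$ of $A3^j$ times. This average has $q3^h$ terms, and it is at most twice the prefix discrepancy.

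Fix a coloring and condition on the first $j$ ternary digits of every coordinate of every point. Let $\bar a$ be the mean of $a_{I'}$ over the three children $I'$ of $I$. Then $\bar a-a_I$ makes an independent jump, uniform on $\{0,\pm\frac13\}$, at each arrival in $I$. Let $B$ have thirds $B_1,B_2,B_3$, and write $\midp=(\max+\min)/2$. Then
\[
\sum_{I'}\osc_Ba_{I'}\ge3\osc_B\bar a\ge\sum_{l=1}^3\osc_{B_l}\bar a+2\,|\midp_{B_3}\bar a-\midp_{B_1}\bar a| .
\]
The jumps during $B_2$ shift $\bar a$ on $B_3$ and leave it unchanged on $B_1$. Let $N$ be their number. By the inequalities of Jensen and Khintchine, the conditional mean of $O_{j+1}-O_j$ is at least $c$ times the average of $\sqrt N$. Each $N$ is binomial with mean $A$ and does not depend on the coloring. So these lower bounds have expected sum at least $ch\sqrt A$.

One new digit changes at most three terms of $O_{j+1}$, each by at most $1$. There are $hnq$ digits in all. By bounded differences, the total deviation of the $O_{j+1}$ from their conditional means is subgaussian with variance proxy $Chnq/(q3^h)^2$. Its expected maximum over all $2^n$ colorings is therefore at most $CA\sqrt{h/q}$. Hence
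\[
\E\min_\chi O_h\ge ch\sqrt A-CA\sqrt{h/q}.
\]
Take $A$ within a factor $3$ of $\varepsilon q\log n$, for a small constant $\varepsilon$. Then $h=\Theta(\log n)$, and the right side is $\Omega(\sqrt q\log^{3/2}n)$.
\end{proof}

\appendix
\section{Missing Proof in Section~\ref{sec:noise}}\label{app}

\begin{proof}[Proof of Fact~\ref{fact:overlap}]
The intersection of $R_{r^1}(z),\dots,R_{r^8}(z)$ is $R_s(z)$, where $s$ is the coordinatewise maximum of the eight shapes. At most $(|s|-\ell)^d$ shapes $r\le s$ have $|r|>\ell$. Grouping by $j=|s|-\ell$ gives
\[
\int N_\ell(x,z)^8dx\le\sum_{j\ge1}(\ell+j+1)^{d-1}\,2^{d-\ell-j}\,j^{8d}\le C2^{-\ell}(\ell+1)^{d-1}.
\]
In one dimension, $|\Delta_r\one_{[0,z]}|\le\one_{R_r(z)}$ and $|\Delta_r\one_{[x,1]}|\le\one_{R_r(x)}$. Taking products gives the same bounds in dimension $d$. Moreover, $z\in R_r(x)$ if and only if $x\in R_r(z)$. When $x_i\ne z_i$ for all $i$, both Haar expansions terminate at the point in question, and the two pointwise bounds follow.

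Finally, $P_\ell=\sum_{r'}\Delta_{r'}\otimes\mathsf A_{\ell-|r'|}$, where $r'\in\mathbb Z_{\ge0}^{d-1}$ and $|r'|\le\ell$. There are at most $(\ell+1)^{d-1}$ terms, and each maps $\one_{[0,z]}$ to a function bounded by $1$.
\end{proof}

\end{document}
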